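# Addition has linear-size constant-depth circuits, and the two-variable Crane Beach conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two $n$-bit integers can be added by a constant-depth circuit with $O(n)$ unbounded fan-in AND, OR and NOT gates. It follows that every regular language in $\mathrm{AC}^0$ has constant-depth circuits of linear size. This determines the regular languages of two-variable logic with arbitrary numerical predicates. It also refutes the Crane Beach conjecture and the Straubing property for that logic.

## 1. Introduction

Circuits have NOT gates and unbounded fan-in AND and OR gates. *Size* means the number of gates. $\mathrm{LAC}^0$ is the class of languages with circuits of constant depth and size $O(n)$.

### Previous results

Chandra, Fortune and Lipton [CFL85] computed addition, and prefix products in finite aperiodic monoids, in constant depth with $O(nf^{-1}(n))$ wires. Here $f$ is any unbounded nondecreasing primitive recursive function, and the depth depends on $f$. Koucký [Kou09] extended this bound to all regular languages in $\mathrm{AC}^0$; see [GM26] for a recent account.

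In constant depth, $O(n)$ *wires* do not suffice for addition [CFL83, DDPW83]. The regular languages for which they do suffice are known [KPT05, CP22]. Whether $O(n)$ *gates* suffice for addition is a long-standing question [RW91, CR96, KPT05, KLPT06], stated as an open problem in [Kou09]. The conjectured answer was no (see [Pap15]).

The question has a logical form. Koucký, Lautemann, Poloczek and Thérien [KLPT06] proved that $\mathrm{LAC}^0=\mathrm{FO}^2[\mathrm{Arb}]$, two-variable first-order logic with arbitrary numerical predicates. A letter is *neutral* for a language if inserting or deleting it never changes membership. The *Crane Beach conjecture for $\mathrm{FO}^2$* says that every language in $\mathrm{FO}^2[\mathrm{Arb}]$ with a neutral letter is in $\mathrm{FO}^2[<]$. It implies a superlinear lower bound for addition. Its analogue for full first-order logic is false [BILST05].

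Paperman [Pap15] proved the conjecture for $\mathrm{FO}^2[<,\mathcal F]$, where $\mathcal F$ is the class of finite-degree predicates. He also showed that one further predicate, $\mathrm{MSB}_0$, gives all neutral-letter languages of $\mathrm{FO}^2[\mathrm{Arb}]$. Related collapse results were later proved for $\mathrm{FO}[<,\mathcal F]$ [CP17] and for the regular neutral-letter languages of $\Sigma_2[\mathrm{Arb}]$ [BCPZ22].

### New results

For a word $w$ over $\{0,1,*\}$, let $\mathrm{val}(w)$ be its last letter different from $*$, or $*$ if there is none. Let $\mathrm{LAST}_n$ map $w_1\cdots w_n$ to the list of all values $\mathrm{val}(w_1\cdots w_i)$.

**Theorem 1.** $\mathrm{LAST}_n$ and the addition of two $n$-bit integers have circuits of constant depth and size $O(n)$.

**Theorem 2.** Every regular language in $\mathrm{AC}^0$ is in $\mathrm{LAC}^0$. Every regular language whose syntactic monoid contains only solvable groups has $\mathrm{ACC}^0$ circuits of size $O(n)$.

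**Theorem 3.** $\mathrm{FO}^2[\mathrm{Arb}]$ and $\mathrm{FO}[\mathrm{Arb}]$ define the same regular languages, namely those of $\mathrm{FO}[<,\mathrm{mod}]$. In particular, the neutral-letter language $(ac^*b+c)^*$ is in $\mathrm{FO}^2[\mathrm{Arb}]$, although it is not in $\mathrm{FO}^2[<,+1,\mathrm{mod}]$.

So the Crane Beach conjecture for $\mathrm{FO}^2$ is false. The Straubing property [Str94], which says that regular numerical predicates suffice for all regular languages of a logic, also fails for $\mathrm{FO}^2$.

### Idea of the proof

Cut the input into nested blocks. We reduce addition to letting every block, at all scales at once, read and write one sub-block of its choice. Spending one gate per position per scale is too expensive, so many positions must share one OR gate, which we call a *line*. A line is useful only if a single position speaks on it. Each position has $O(1)$ gates, so it can use only $O(1)$ *colours* to avoid collisions.

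We give a collision-free schedule with four colours, defined by a sequential rule that runs from large scales to small ones. The difficulty is to evaluate this rule in constant depth. We arrange that the rule is trivial outside a set called the *front*, and that the front has its own two-colour schedule which can be computed directly. Communication along the two-colour schedule then computes the four-colour one.

## 2. Blocks and the copying theorem

We use two elementary facts.

* Any $r$ Boolean functions of $m$ bits can be computed in constant depth with $O(2^m+r)$ gates, by sharing minterms.
* If an element of a finite set is given by its indicator vector, then any predicate of that element costs one OR gate.

Put $s_0=N_0=\Lambda_0=1$ and $X_0=\{\varepsilon\}$. For $k\ge1$ define

$$F_k=2^{20s_{k-1}},\qquad b_k=2^kF_k,\qquad N_k=N_{k-1}b_k,\qquad t_k=N_kb_k,$$

$$Z_k=\{0,\dots,b_k-1\},\qquad D_k=\{0,\dots,N_k-1\}\times\{0,1\}\times X_{k-1},\qquad Y_k=\{0,\dots,t_k-1\}^{D_k},$$

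$$X_k=\{\varepsilon\}\cup(Y_k\times X_{k-1}),\qquad \Lambda_k=\Lambda_{k-1}|Y_k|,\qquad s_k=N_k\Lambda_k .$$

Thus $X_k$ is the set of sequences $(y_k,\dots,y_{i+1})$ with $0\le i\le k$ and $y_j\in Y_j$. We call these sequences *addresses*. The number $\Lambda_k$ is a power of two, and

$$|X_k|<2\Lambda_k,\qquad |Y_k|\ge 2^{k+1},\qquad \Lambda_k\ge4^k,\qquad s_k=s_{k-1}b_k|Y_k|.$$

Write $\lg x=\max(1,\log_2x)$, and $\lg^{(j)}$ for its $j$-th iterate. The numbers $b_k$, $t_k$ and $|D_k|$ are all $2^{O(s_{k-1})}$. Hence $\lg^{(2)}s_k=O(s_{k-1})$, and so

$$\lg^{(5)}s_k=O(\sqrt{s_{k-2}})\qquad(k\ge2). \tag{1}$$

Fix an even $K$ and let $n=s_K$. General lengths are treated at the end of Section 6. A computation is *cheap* if it takes $O(n)$ gates and $O(1)$ depth, with constants independent of $K$.

Identify the $n$ positions with the tuples $(z_K,y_K,\dots,z_1,y_1)$ in lexicographic order, where $z_k\in Z_k$ and $y_k\in Y_k$. A *$k$-block* is obtained by fixing all coordinates of index greater than $k$. It is an interval of length $s_k$.

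For even $k$, we call a $k$-block a *$k$-cell*. If $k\ge2$, its *subcells* are the $(k-2)$-cells inside it. A *selection* chooses at most one subcell in each cell, and is given by one bit per subcell.

**Theorem 4 (copying).** Given a selection, the following operations are cheap.

* **Read.** Given $w\in\{0,1\}^n$, output for every $k$-cell with $k\ge 2$ the restriction of $w$ to its selected subcell, or zeros if it has none.
* **Write.** Given a string $M_\beta\in\{0,1\}^{s_{k-2}}$ for every $k$-cell $\beta$ with $k\ge 2$, place each $M_\beta$ on the selected subcell of $\beta$, if there is one. Output at each position the OR of the bits placed there.

Sections 3–5 prove this theorem.

## 3. Sharing gates

### The forest

A *node of height $k$*, for $0\le k\le K$, is a tuple

$$u=(z;\,y_K,\dots,y_{k+1}),\qquad z\in Z_1\times\dots\times Z_K .$$

For $x\in X_k$, let $u\cdot x$ be the node obtained by appending $x$. If $k\ge1$, the children of $u$ are the nodes $u\cdot y$ with $y\in Y_k$. This defines a forest with one tree for each $z$, and its leaves are the positions. A node counts as its own ancestor and descendant.

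The *block of $u$* is the $k$-block that has the same coordinates of index greater than $k$. A $k$-block is the block of $N_k$ nodes, one for each $(z_1,\dots,z_k)$, and their sets of leaves partition it. There are $n/\Lambda_k$ nodes of height $k$, and at most $2n$ nodes in all.

Give each node of height $k$ a *register* of $a_k=10\Lambda_k/2^k$ bits. We have

$$a_k\ge10\sqrt{\Lambda_k}\ge2\log_2\Lambda_k+2,\qquad\text{and}\qquad a_k\ge\Lambda_{k-1}\ \text{ for }k\ge1. \tag{2}$$

All registers together hold at most $20n$ bits. Those in a subtree of height $h$ hold at most $20\Lambda_h\le20s_h$ bits.

An *operation of height $h$* is any function that maps the register contents of such a subtree, indexed by $X_h$, to new contents. Every operation of height $h$ has a constant-depth circuit of size $O(F_{h+1})$.

### Networks and schedules

A *network* is a fixed collection of processors and lines.

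* A *processor* $P$ has a height $h<K$, an operation $f_P$ of height $h$, and at least one line.
* A *line* belongs to one processor, say of height $h$, and has an address $x\in X_h$. It is a set of nodes of the form $u\cdot x$ with $u$ of height $h$. Its *cost* is $F_{h+1}$.

A *schedule* gives one of at most four colours to some nodes and some lines. It also assigns to some processors a *client*, which is a node of the same height as the processor. We require:

* **(S1)** Clients of distinct processors have disjoint subtrees, and every coloured node descends from a client.
* **(S2)** A processor without a client has no coloured line. If $P$ has client $u$, then for each address $x$ exactly one line of $P$ with address $x$ is coloured. That line contains $u\cdot x$, and $u\cdot x$ is either uncoloured or has the colour of the line.
* **(S3)** No node of that line other than $u\cdot x$ has the colour of the line.

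**Lemma 5.** Fix a network of total cost $O(n)$. Given the registers, and the node and line colours of a schedule, the following computation is cheap. For each processor $P$ with a client, apply $f_P$ to the client's subtree, reading the registers of uncoloured nodes as zero. Output the resulting registers at coloured nodes, and zeros at all uncoloured nodes.

*Proof.* Let $R(p)$ be the register of node $p$. Write $[p:\chi]$ and $[\ell:\chi]$ for the bits saying that node $p$ or line $\ell$ has colour $\chi$. All formulas are applied bitwise. For each line compute

$$U(\ell)=\bigvee_\chi\Big([\ell:\chi]\wedge\bigvee_{p\in\ell}\big([p:\chi]\wedge R(p)\big)\Big).$$

The innermost conjunctions are computed once per node and colour, and are shared by all lines.

The input of $P$ at address $x$ is the OR of $U(\ell)$ over its lines with that address. By (S2) and (S3), a processor with a client receives exactly the required input.

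Evaluate every $f_P$. Let $V(\ell)$ be the output of the processor of $\ell$ at the address of $\ell$. At node $p$, output

$$\bigvee_\chi\Big([p:\chi]\wedge\bigvee_{\ell\ni p}\big([\ell:\chi]\wedge V(\ell)\big)\Big).$$

Here the innermost conjunctions are computed once per line and colour. An uncoloured node receives zero. By (S1)–(S3), a coloured node lies on exactly one line of its own colour, and this line carries the required value.

We used $O(1)$ gates per register bit, and $O(F_{h+1})$ gates for each processor of height $h$ and each of its lines. The depth is constant. ∎

## 4. The main construction

### 4.1 Dead nodes

The coordinates of a vector in $Y_k$ are indexed by triples $(m,o,x)\in D_k$. Those with first entry $m$ form *group $m$*.

Let $c,y\in Y_k$ and $0\le m\le N_k$. We say that $y$ has *distance $m$ from $c$* if it differs from $c$ in exactly one coordinate in each of the groups $0,\dots,m-1$, and nowhere else. If there is no such $m$, the distance is $\infty$. If $1\le m<\infty$ and the differing coordinate in group $m-1$ is $(m-1,o,x)$, then $y$ has *label* $(o,x)$. The definition gives:

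> **(T)** If $y$ has distance $m<N_k$, then changing its coordinate $(m,o,x)$ to any other value gives a vector of distance $m+1$ and label $(o,x)$.

Suppose that every $k$-block with $k\ge1$ is given a *centre* in $Y_k$, as an indicator vector. The centres are inputs to the circuit. The centre of a node is the centre of its block.

Let $u=v\cdot y$ be a node of height $k-1$, with parent $v$.

* Its distance $d(u)$, and its label if it has one, are those of $y$ relative to the centre of $v$.
* Its *rank* $r(u)\in\{0,\dots,N_k-1\}$ is the number with mixed-radix digits $z_1,\dots,z_k$, where **$z_1$ is the most significant digit**. Siblings have the same rank.
* It is *hit* if $d(u)\le r(u)$.

A node is *dead* if it has a hit ancestor, and *alive* otherwise. Roots are alive. A *maximal dead subtree* is the subtree of a dead node whose parent is alive.

**Proposition 6.** Fix an operation $f_h$ of each height $h<K$. Given the centres and the registers, it is cheap to apply $f_h$ to every maximal dead subtree of height $h$, for all $h$ at once, and to output zeros at alive nodes.

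The rest of this section proves the proposition.

### 4.2 The front

For $1\le k\le K$, two nodes of height $k-1$ are in the same *row* if they agree outside $z_1,\dots,z_k$. They are in the same *bundle* if they agree outside $z_k$. A row has one node of each rank. A bundle has $b_k$ nodes and lies in one row.

A *front node* is an alive non-root node such that all nodes of greater rank in its row are dead. Each row has at most one front node.

**Lemma 7.**

(a) An alive non-root node $u$ with $d(u)=r(u)+1$ is a front node.

(b) If $u$ is a front node and $u'$ is in its bundle, possibly with $u'=u$, then every alive child of $u'$ is a front node.

*Proof.* Let $u$ have height $k-1$.

(a) The nodes in the row of $u$ have the same coordinate $y_k$, and their parents have the same block. So they all have the same distance. Those of greater rank than $u$ are therefore hit.

(b) Let $p$ be an alive child of $u'$. The nodes $p$ and $u$ share $z_1,\dots,z_{k-1}$, so $r(u)<b_k(r(p)+1)$. Let $p'$ be in the row of $p$, with $r(p')>r(p)$. The parent of $p'$ is in the row of $u$ and has rank at least $b_kr(p')>r(u)$. That parent is dead, so $p'$ is dead. ∎

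A *head* is a front node whose parent is not a front node. By (b), all alive descendants of a front node are front nodes. Hence distinct heads have disjoint subtrees, and the front nodes are exactly the alive descendants of heads.

The predicates "hit", "dead", "front" and "head" are cheap. Whether a node is hit is a predicate of one centre. Each of the other three takes $O(1)$ further gates per node.

### 4.3 A sequential rule

We now define data at the alive nodes, from the roots down. Section 4.4 computes them in constant depth.

Each alive node $v$ carries at most one *ban*, which is a pair $(p,\pi)$ with $p$ a descendant of $v$ and $\pi\in\{0,1\}$. The ban will prevent $p$ from receiving a colour whose first component is $\pi$. Roots carry no ban.

Each alive non-leaf node $v$ makes a *choice* $(\pi_v,o_v)\in\{0,1\}^2$.

* If $v$ has no ban, its choice is $(0,0)$.
* If $v$ has the ban $(p,\pi)$, then $\pi_v=1-\pi$. If moreover $p$ descends from a child of $v$ that has a label $(o,x)$, then $o_v=1-o$. Otherwise $o_v=0$.

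An alive child $u$ of $v$ receives a ban in exactly the following cases.

1. If $d(u)=r(u)+1$ and $u$ has a label of the form $(o_v,x)$, then $u$ receives the ban $(u\cdot x,\pi_v)$.
2. If $v$ has a ban $(p,\pi)$ and $p$ descends from $u$, then $u$ inherits this ban.

By the definition of $o_v$, the two cases never apply to the same child. So the rule is well defined. A ban $(p,\pi)$ persists along the path towards $p$ for as long as that path is alive.

By Lemma 7(a), bans are created only at front nodes. By Lemma 7(b), they are inherited only by front nodes. Consequently:

> **(N)** An alive node outside the front has no ban. If it is not a leaf, its choice is $(0,0)$.

### 4.4 The first network computes the choices

**Lemma 8.** Given the centres, computing the choices of all alive non-leaf nodes is cheap.

*Proof.* **The network.** For each bundle $B$ of height $k-1$, create a processor of height $k-1$. For each $x\in X_{k-1}$, give it the line $\{u\cdot x:u\in B\}$.

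For fixed $k$, these lines are disjoint and have $b_k$ nodes each. The total cost is therefore at most $\sum_k2nF_k/b_k\le2n$.

**The schedule.** Colour each front node with the parity of the height of the head above it. A bundle contains at most one head. If it contains one, make that head the client of its processor, and colour all lines of the processor with the parity of its height. These colours are cheap: a node needs only its own status and ORs over its ancestors.

Conditions (S1) and (S2) follow from the description of heads in Section 4.2.

For (S3), let $u$ be a head of height $k-1$, and let $u'\ne u$ be in its bundle. Suppose that $u'\cdot x$ is coloured. Then $u'$ is alive. It is not a front node, because it shares a row with $u$. So $x\ne\varepsilon$. The child of $u'$ on the path to $u'\cdot x$ is alive, and is a front node by Lemma 7(b). This child is therefore the head above $u'\cdot x$. Its height is $k-2$, so the colour of $u'\cdot x$ differs from that of the line.

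**The registers.** For every non-root node $u$, define a *provisional ban*. It is $(u\cdot x,0)$ if $d(u)=r(u)+1$ and $u$ has a label $(0,x)$, and it is absent otherwise. By (N), applied to the parent, the provisional ban of a head is its true ban.

Load each register with the node's centre and its provisional ban, where these are defined. Encode both in binary, using an address relative to the node for the ban. At height $h$ this takes at most $2\log_2\Lambda_h+2$ bits, so it fits by (2). Each bit is a predicate of one centre and costs one gate.

**The operations.** The processor of a bundle of height $k-1$ takes the top node to be alive and reads its ban from the top register. It runs the rule of Section 4.3 down the subtree and outputs the choice at every alive non-leaf node. On malformed inputs it outputs zeros.

This is a fixed function of the registers. Indeed, the ranks of the proper descendants depend only on $z_1,\dots,z_{k-1}$, which are constant on the bundle. The rule consults the centres of alive nodes only. All alive descendants of a head are coloured, so zeroing the uncoloured registers does no harm.

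Lemma 5 now delivers the correct choice to every non-leaf front node. Every other alive non-leaf node receives $(0,0)$, which is correct by (N). ∎

### 4.5 The second network serves the dead subtrees

**The network.** Let $v$ have height $k\ge1$, and let $0\le m<N_k$. Identify the children of $v$ with $Y_k$. Partition them into *$m$-faces*, where two children are in the same $m$-face if they agree outside group $m$. Create one processor for each triple $(v,m,\Phi)$ with $\Phi$ an $m$-face. It has height $k-1$ and operation $f_{k-1}$.

For each $o\in\{0,1\}$ and $x\in X_{k-1}$, partition $\Phi$ into sets $I$ of $t_k$ children that agree outside the coordinate $(m,o,x)$. For each such $I$, give the processor the line $\{u\cdot x:u\in I\}$. This line has address $x$, and we call $o$ its *option*.

For fixed $k$, a node lies on at most $2N_k$ of these lines, one for each pair $(m,o)$. So there are at most $4nN_k/t_k=4n/b_k$ lines for this $k$. The total cost is at most $\sum_k4nF_k/b_k\le4n$.

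**The schedule.** Let $u$ be dead with alive parent $v$, and put $m=d(u)$. Then $u$ is hit, so $m\le r(u)<N_k$. Make $u$ the client of the processor $(v,m,\Phi)$ with $u\in\Phi$. No processor gets two clients, because a child of distance $m$ agrees with the centre on group $m$.

Give the colour

$$(\pi_v,\ m\bmod2)$$

to all descendants of $u$. For each $x$, give the same colour to the line of this processor that has address $x$ and option $o_v$ and contains $u\cdot x$. Conditions (S1) and (S2) hold by construction, and the coloured nodes are exactly the dead ones.

For (S3), take another node $p=u'\cdot x$ of such a line. By (T), the sibling $u'$ has distance $m+1$ and label $(o_v,x)$. There are two cases.

* **$m<r(u)$.** Then $u'$ is also a client. So $p$ has the colour $(\pi_v,(m+1)\bmod2)$, which differs from that of the line.
* **$m=r(u)$.** Then $u'$ is alive and receives the ban $(p,\pi_v)$. If $p$ is alive, it is uncoloured. Otherwise its lowest alive ancestor $v'$ carries this ban. The colour of $p$ then has first component $\pi_{v'}=1-\pi_v$.

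So (S3) holds.

**Computing the colours.** The choices are cheap by Lemma 8.

The line given by $v,m,o,x,I$ is coloured exactly when four conditions hold: $v$ is alive, $o=o_v$, the children of $v$ have rank at least $m$, and $I$ contains a child of distance $m$. The third condition does not depend on the input, and the fourth is a predicate of the centre of $v$. So the colour of a line takes $O(1)$ gates.

Likewise, $O(1)$ gates per node decide whether it is a client of a given colour. An OR over ancestors then gives the colour of each node.

Lemma 5 completes the proof of Proposition 6. ∎

## 5. Proof of the copying theorem

If a $k$-cell has a selected subcell, let its centre be the $y_k$-coordinate of that subcell. Let all other centres be the zero vector. The indicator vectors take $O(|Y_k|)$ gates per $k$-block, hence $O(\sum_kn/b_k)=O(n)$ gates in all.

For a node $p$ of even height less than $K$, let $\mathrm{sel}(p)$ be the selection bit of its block, and store this bit in its register. If $\mathrm{sel}(p)=1$, then the parent of $p$ has distance $0$ and is hit. Therefore:

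> **(D)** If $\mathrm{sel}(p)=1$, then the whole subtree of the parent of $p$ lies in one maximal dead subtree.

Let $k\ge2$ be even. Describe a position inside a $(k-2)$-cell by its *offset* $(\zeta,x)$, where $\zeta=(z_1,\dots,z_{k-2})$ and $x=(y_{k-2},\dots,y_1)$. This position is the leaf $p\cdot x$, where $p$ is the node of that cell with digits $\zeta$. There are $\Lambda_{k-2}$ values of $x$, so by (2) a register of height $k-1$ can hold one bit for each.

**Read.** Store $w$ in the leaves. At each node $u$ of odd height $k-1$, consider the bits

$$A(u,x)=\bigvee_{p\text{ child of }u}\big(\mathrm{sel}(p)\wedge w(p\cdot x)\big).$$

If $u$ is alive, these bits are zero by (D). If $u$ is dead, they are fixed functions of the registers in its maximal dead subtree. So Proposition 6 computes all of them.

The output for a $k$-cell $\beta$ at offset $(\zeta,x)$ is the OR of $A(u,x)$ over the nodes $u$ of height $k-1$ that have digits $\zeta$ and whose blocks lie in $\beta$. These ORs number $\sum_k ns_{k-2}/s_k=O(n)$.

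**Write.** At each node $u$ of odd height $k-1$, store the bits $M(u,x)=M_\beta(\zeta,x)$. Here $\beta$ is the $k$-cell containing the block of $u$, and $\zeta$ consists of the first $k-2$ digits of $u$. The required output at a leaf $q$ is

$$\bigvee\big(\mathrm{sel}(p)\wedge M(\mathrm{parent}(p),x)\big),$$

taken over all ways to write $q=p\cdot x$ with $p$ of even height less than $K$.

If $q$ is alive, this is zero by (D). If $q$ is dead, then by (D) we may keep only the terms in which the parent of $p$ lies in the maximal dead subtree of $q$. So Proposition 6 computes this output as well. ∎

## 6. Proof of Theorem 1

We need a weak form of the bound of [CFL85], and include the standard proof.

**Lemma 9.** For each fixed $j\ge1$, $\mathrm{LAST}_m$ has constant-depth circuits of size $O(m\lg^{(j)}m)$.

*Proof.* The value of a single word of length $g$ takes $O(g)$ gates: it is $a\in\{0,1\}$ exactly when some letter equals $a$ and all later letters are $*$. So the values of all dyadic intervals take $O(m\lg m)$ gates. Each prefix is a concatenation of $O(\lg m)$ dyadic intervals, so its value takes $O(\lg m)$ more gates. This proves the case $j=1$.

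To pass from $j$ to $j+1$, cut the word into pieces of length $g=\lceil\lg^{(j)}m\rceil$. Solve each piece with $O(g\lg g)$ gates. Apply case $j$ to the word formed by the values of the pieces, using $O(m)$ gates. Combine the two answers with $O(1)$ gates per position. ∎

Now let $n=s_K$ and $w\in\{0,1,*\}^n$, with two bits per letter. A cell is *blank* if it contains only $*$. There are at most $2n$ cells. So it is cheap to find the blank cells, and the first and last non-blank subcell of each cell.

**Step 1: the value of every cell.** The value of a $0$-cell is its letter. In each larger non-blank cell, select the last non-blank subcell and Read it. Compute the value of the copy with $O(s_{k-2})$ gates per $k$-cell. Blank cells have value $*$. This step is cheap.

**Step 2: prefixes among subcells.** If a cell has subcells $\gamma_1,\dots,\gamma_m$ in order, put

$$\lambda(\gamma_i)=\mathrm{val}\big(\mathrm{val}(\gamma_1)\cdots\mathrm{val}(\gamma_{i-1})\big).$$

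For the cell consisting of the whole word, put $\lambda=*$.

A $k$-cell has $m=s_k/s_{k-2}$ subcells. By Lemma 9 with $j=5$ and by (1), their $\lambda$-values take $O(m\sqrt{s_{k-2}})$ gates. The total over all cells is $O(\sum_kn/\sqrt{s_{k-2}})=O(n)$.

**Step 3: the outputs.** Let $\mathrm{Init}(\gamma)$ be the longest initial segment of the cell $\gamma$ that contains only $*$. For $a\in\{0,1\}$ we claim that

$$\mathrm{val}(w_1\cdots w_q)=a\iff w_q=a,\ \text{ or }\ q\in\mathrm{Init}(\gamma)\text{ for some cell }\gamma\text{ with }\lambda(\gamma)=a .$$

The implication from right to left is immediate. Conversely, suppose that the value is $a$ and $w_q=*$. Take the largest cell $\gamma$ with $q\in\mathrm{Init}(\gamma)$. It exists because the cell $\{q\}$ qualifies, and it is not the whole word. The next larger cell has a letter other than $*$ before $q$, while $\gamma$ has none. Hence $\lambda(\gamma)=a$.

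It remains to compute, for each $a$, the union of the sets $\mathrm{Init}(\beta)$ over the cells $\beta$ with $\lambda(\beta)=a$. The $0$-cells are handled directly. For a larger cell $\beta$, the set $\mathrm{Init}(\beta)$ has two parts.

* The first part is the initial run of blank subcells. Flag these subcells, when $\lambda(\beta)=a$, with one AND gate each. Each position then takes the OR of the flags of the cells containing it.
* The second part is $\mathrm{Init}(\gamma)$ for the first non-blank subcell $\gamma$, if there is one. Select $\gamma$ and Read it. Compute the indicator of $\mathrm{Init}(\gamma)$, masked by the bit $[\lambda(\beta)=a]$, with one AND gate per position of the copy. Then Write it back.

Both parts are cheap. This computes $\mathrm{LAST}_n$ when $n=s_K$.

**General lengths.** Take the largest even $K$ with $s_K\le n$. Pad the word with $*$ and cut it into $m=\lceil n/s_K\rceil\le s_{K+2}$ pieces of length $s_K$. Solve each piece as above. By Lemma 9 and (1), the word formed by the values of the pieces can be solved with $O(m\sqrt{s_K})=O(n)$ gates. Combine the answers with $O(1)$ gates per position.

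**Addition.** Let the summands have bits $\alpha_i$ and $\alpha'_i$, least significant first. Put $w_i=\alpha_i$ if $\alpha_i=\alpha'_i$, and $w_i=*$ otherwise. The carry out of position $i$ is $1$ exactly when $\mathrm{val}(w_1\cdots w_i)=1$. Each bit of the sum takes $O(1)$ further gates. ∎

## 7. Regular languages and logic

*Proof of Theorem 2.* We use the Krohn–Rhodes theorem [KR65] in the following form. Every finite deterministic automaton is simulated by a cascade of finitely many components. Each component is of one of two kinds:

* a two-state automaton in which every action keeps the state or resets it to a constant;
* a simple group that divides the transition monoid, acting on itself by multiplication.

At each step, the action on a component is a fixed function of the input letter and the current states of the earlier components. The state of the original automaton is a fixed function of the states of the components.

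Compute the state sequences of the components one after another. Given the sequences of the earlier components, the $n$ actions on the next one take $O(n)$ gates. For a two-state component, the state sequence is then an instance of $\mathrm{LAST}_{n+1}$, with the initial state as first letter.

If the transition monoid is aperiodic, there are no group components. Theorem 1 then gives constant depth and size $O(n)$.

If all groups in the monoid are solvable, each group component is cyclic of some prime order $p$. Its states are prefix sums modulo $p$, which take $O(1)$ Boolean and $\mathrm{MOD}_p$ gates per position. This proves the second statement.

For the first statement, recall that a regular language is in $\mathrm{AC}^0$ if and only if it is definable in $\mathrm{FO}[<,\mathrm{mod}]$ [BCST92]. This is first-order logic with the order and the predicates $x\equiv i\pmod q$. Annotate each letter with its position modulo a common multiple of the moduli in the sentence. The annotation can be hard-wired. The sentence becomes an $\mathrm{FO}[<]$ sentence over the annotated alphabet, so its language is recognized by an aperiodic automaton [MP71]. The aperiodic case now applies. ∎

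*Proof of Theorem 3.* We have $\mathrm{FO}^2[\mathrm{Arb}]=\mathrm{LAC}^0$ [KLPT06] and $\mathrm{FO}[\mathrm{Arb}]=\mathrm{AC}^0$ (see [Str94]). The first statement follows from Theorem 2 and [BCST92].

The language $L=(ac^*b+c)^*$ has the neutral letter $c$. It is in $\mathrm{FO}[<]$, since it says that the other letters, if any, alternate, beginning with $a$ and ending with $b$. Hence $L\in\mathrm{FO}^2[\mathrm{Arb}]$.

The syntactic monoid of an $\mathrm{FO}^2[<]$ language satisfies $(xy)^\omega x(xy)^\omega=(xy)^\omega$, where $\omega$ denotes the idempotent power [TW98]. For every $m$, the word $(ab)^m$ is in $L$ and $(ab)^ma(ab)^m$ is not. So $L\notin\mathrm{FO}^2[<]$.

By the main theorem of [Pap15], $L\notin\mathrm{FO}^2[<,\mathcal F]$. The successor relation has finite degree, and so do the modular predicates when encoded on the diagonal. Hence $L\notin\mathrm{FO}^2[<,+1,\mathrm{mod}]$. ∎

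## 8. Remarks

**Paperman's theorem is sharp.** By Theorem 3 and the reduction in [Pap15], the language $L$ is in $\mathrm{FO}^2[<,\mathcal F,\mathrm{MSB}_0]$. So the one predicate missing from his collapse theorem cannot be added.

**Few gates and few wires together.** Let $g=f^{-1}(n)$ be as in the introduction, with $1\le g\le n$. Cut the input into pieces of length $g$. Apply Theorem 1 to each piece, using $O(g)$ gates and hence $O(g^2)$ wires. Apply [CFL85] to the values of the pieces, using $O(n)$ wires. This gives a constant-depth adder with $O(n)$ gates and $O(nf^{-1}(n))$ wires.

**What remains open.** The construction is explicit, but its constants are very large. We have not determined the least depth at which linear size is possible. We also do not decide whether $\mathrm{LAC}^0$ contains a non-regular language with a neutral letter.
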